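\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools,enumerate,hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Def}{Def}
\newcommand{\De}{\mathrm{D}^{\mathrm b}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
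\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathbb U}
\newcommand{\La}{\Lambda_{\mathrm{alg}}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\pr}[1]{\langle #1\rangle}

\begin{document}

\title[Moduli spaces on K3 surfaces as moduli spaces on each other]{Moduli spaces on K3 surfaces as moduli spaces of stable vector bundles on each other}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ and $N$ be any two smooth projective moduli spaces of stable sheaves, or of Bridgeland stable objects, on a projective K3 surface, both of positive dimension. We prove that $N$ is a connected component of a moduli space of slope stable twisted sheaves on $M$, and that this component consists of vector bundles. If $M$ is fine, no twist is needed and the polarization of $M$ can be prescribed arbitrarily. The main step is a duality: when $M$ and $N$ parametrize objects of the same phase, the relative $\Ext^1$ on $M\times N$ is a complete family of stable bundles in both directions.
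\end{abstract}

\maketitle

\section*{Introduction}

A smooth projective moduli space $M$ of stable sheaves on a K3 surface $X$ is an irreducible holomorphic symplectic manifold. When $M$ is a surface, the work of Mukai \cite{Muk} shows that the relation between $X$ and $M$ is symmetric: $X$ is in turn a moduli space of possibly twisted sheaves on $M$. In higher dimensions stable sheaves on $M$ are hard to construct, and one would like to know how much of this symmetry survives.

Reede and Zhang \cite{RZ2} considered two series of K3 surfaces, of Picard number one and two, each with a fine moduli space $M\cong X^{[k]}$ of stable vector bundles. They proved that the wrong-way fibers $\cE|_{\{y\}\times M}$ of the universal bundle are slope stable for some polarization near the boundary of the ample cone, and that they identify $X$ with a connected component of a moduli space of sheaves on $M$. Ideal sheaves and certain torsion sheaves had been treated in \cite{RZ1}, and Wray \cite{Wra} treated compact moduli spaces of slope stable bundles by gauge theory.

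Components of higher dimension are known when $M$ is a Hilbert scheme. They come from tautological bundles \cite{Sch,Wan,Sta}, from Addington's functor \cite{Ree}, and from the generalized tautological bundles of Krug, Reede and Zhang \cite{KRZ}. These constructions start from vector bundles on $X$ and use a specially chosen polarization. Modular bundles give further examples, in which the dimensions of the two spaces are related; see \cite{OG,BBMVZ}. This leaves two questions:
\begin{itemize}
\item For which pairs $M$, $N$ of moduli spaces on $X$ is $N$ a connected component of a moduli space of stable vector bundles on $M$?
\item Which polarizations of $M$ can be used?
\end{itemize}

By a \emph{moduli space on $X$} we mean a space $M_\sigma(v)$ of Bridgeland stable objects, where $v$ is primitive, $v^2\geqslant0$, and $\sigma\in\Stab^\dagger(X)$ is generic for $v$. This includes $X$, its Hilbert schemes, and the Gieseker moduli spaces of any rank for such $v$ and generic polarizations. For fine $M$ the answer to both questions is ``all of them''.

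\begin{thm}\label{thm:main}
Let $X$ be any projective K3 surface, and let $M$ and $N$ be any two moduli spaces on $X$.
\begin{enumerate}[(1)]
\item Suppose that $M=M_\sigma(v)$ and $N=M_\sigma(w)$, where $v\neq w$ have the same phase. Then for every $[F]\in N$ the twisted vector bundle $V_F$ on $M$ with fibers $\Ext^1(F,E)$ is slope stable with respect to the Bayer--Macr\`i class of $\sigma$. The map $F\mapsto V_F$ identifies $N$ with a connected component of a moduli space of stable twisted sheaves on $M$. The same holds with $M$ and $N$ interchanged (see Theorem \ref{thm:duality}).
\item The hypothesis of (1) can always be achieved by applying an autoequivalence to the objects of $N$. Hence $N$ is always a smooth connected component, consisting of vector bundles, of a moduli space of slope stable twisted sheaves on $M$ (see Theorem \ref{thm:any}).
\item If $M$ is fine, then for \emph{every} ample divisor $H$ on $M$, the space $N$ is isomorphic to a smooth connected component, consisting of vector bundles, of a moduli space of untwisted $\mu_H$-stable sheaves on $M$ (see Theorem \ref{thm:everyH}).
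\end{enumerate}
\end{thm}

The bundles of \cite{RZ2} arise in (1) for $w=(0,0,1)$; see Example \ref{ex:RZ}. Part (3) applies in particular to $M=X^{[k]}$ and $N=X$, with no condition on $X$, $k$ or $H$. The bundles in (3) depend on $H$; the wrong-way fibers themselves can become unstable when $H$ varies \cite[\S3.3]{RZ2}. For non-fine $M$ the twist cannot be removed in general (Remark \ref{rem:twist}), and we do not decide whether every polarization can be used in that case.

The proof of (1) begins with surfaces of Picard number at least $13$. There $M$ and $N$ are instanton moduli spaces on a Fourier--Mukai partner, and $V_F$ is a hyperk\"ahler Nahm transform in the sense of \cite{BBH,BJ}. Passing to a partner is an idea from \cite{MYY,BM}, and obtaining stability from gauge theory follows \cite{Wra}. We compute $\Ext$ groups by moving along twistor lines to a Hilbert scheme, where a theorem of Addington and Markman--Mehrotra applies. For small Picard number there need not be an instanton model. We then transport rigid bundles on $M\times N$ along twistor paths, a technique due to Verbitsky and Markman \cite{Ver,Mar20,MM}. Counting these bundles shows that the theorem can only fail along a hypersurface in the deformation space of $X$. This is impossible, since every hypersurface contains surfaces of large Picard number. Part (2) follows from the Howe--Moore theorem. For (3) we show that passing to a syzygy bundle moves the polarization by an amount which does not depend on the bundle. This part builds on Butler's construction \cite{But}; for earlier work on syzygy bundles in higher dimensions see \cite{ELM,Rek}.

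Section 1 contains background material. Sections 2 and 3 treat large and arbitrary Picard number, and Section 4 deals with the polarization. We work over $\CC$.

\section{Background on stability conditions and hyperholomorphic bundles}

\subsection{Stability conditions}\label{sec:stab}

Let $\Lambda=\Lambda(X)=H^*(X,\ZZ)$ be the Mukai lattice, with pairing $\pr{(r,c,s),(r',c',s')}=cc'-rs'-r's$. Its algebraic part $\La$ has signature $(2,\rho(X))$ and orthogonal complement $T(X)$. We write $\Pi_X\subset T(X)_\RR$ for the oriented period plane and $p=(0,0,1)$ for the class of a point. A \emph{root} is a class of square $-2$.

All stability conditions lie in the distinguished component $\Stab^\dagger(X)$. We write the central charge of $\sigma$ as
\[ Z=\pr{-x+i\ell,-}, \qquad x,\ell\in\La\otimes\RR, \]
and call $x$ and $\ell$ the \emph{real} and the \emph{imaginary vector} of $\sigma$. By \cite[Theorem 1.1]{Bri}, $\Stab^\dagger(X)$ is a Galois covering of one of the two components of the set of pairs $(x,\ell)$ spanning a positive plane orthogonal to no root of $\La$. The deck transformations are autoequivalences acting trivially on $\Lambda$. The category $\cP_\sigma(1)$ of semistable objects of phase $1$ does not change if we rescale $x$ or $\ell$ by a positive number, or add a multiple of $\ell$ to $x$. We always normalize so that $x\perp\ell$.

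\begin{defi}
A primitive class $v\in\La$ is \emph{$\sigma$-admissible} if $v^2\geqslant 0$, $Z(v)\in\RR_{<0}$, and every object of $\cP_\sigma(1)$ of class $v$ is stable.
\end{defi}

After rotating $\sigma$, every moduli space on $X$ is the space $M=M_\sigma(v)$ of stable objects of phase $1$ with an admissible class $v$. The following facts are in \cite{BM}. The space $M$ is a projective irreducible holomorphic symplectic manifold of dimension $v^2+2$, and it does not change under small deformations of $\sigma$. There is a universal object $\cE$ on $X\times M$, twisted by a Brauer class $\alpha_M$ on $M$; the space is \emph{fine} if $\alpha_M$ is trivial. The Mukai homomorphism $\theta_v\colon v^\perp\to H^2(M,\ZZ)$ is a Hodge isometry, after dividing by $\ZZ v$ if $v^2=0$. With the appropriate sign of $\theta_v$, the Bayer--Macr\`i class $\theta_v(\ell)$ is ample.

\begin{exam}\label{ex:geom}
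Let $\beta,\omega\in\NS(X)_\RR$ with $\omega$ ample and $\omega^2>2$. Bridgeland's stability condition $\sigma_{\beta,\omega}$ has $-x+i\ell=\exp(\beta+i\omega)$. Its stable objects of phase $1$ are the sheaves $\OO_y$ for $y\in X$, and the shifts $E[1]$ of the $\mu_\omega$-stable vector bundles of slope $\beta\omega$; see \cite[Theorem 0.2]{Huy08}. If $\beta\omega=0$, then $\ell=(0,\omega,0)$.
\end{exam}

The space $\ell^\perp\subset\La\otimes\RR$ has signature $(1,\rho)$. The hyperplanes orthogonal to the roots of $\ell^\perp\cap\La$ cut its set of positive vectors into convex cones, which we call \emph{chambers}.

\begin{lem}\label{lem:compare}
Let $\sigma$ and $\sigma'$ be stability conditions on K3 surfaces $X$ and $X'$, with vectors $(x,\ell)$ and $(x',\ell')$. Let $\varphi\colon\Lambda(X)\to\Lambda(X')$ be a Hodge isometry such that $\varphi(\ell)\in\RR_{>0}\ell'$, and such that $\varphi(x)$ and $x'$ lie in the same chamber. Then $\varphi$ is induced by an equivalence which maps $\cP_\sigma(1)$ onto $\cP_{\sigma'}(1)$.
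\end{lem}

\begin{proof}
We may assume $\varphi(\ell)=\ell'$. The segment from $(x',\ell')$ to $(\varphi(x),\ell')$ lifts to a path from $\sigma'$ to some $\sigma''$. In particular $\varphi$ preserves the orientation of positive planes. Hence it is induced by an equivalence respecting the distinguished components \cite[Appendix]{Har}. After composing with a deck transformation, this equivalence maps $\sigma$ to $\sigma''$.

The category $\cP(1)$ is locally constant along the path. Indeed, a subobject destabilizing $E\in\cP(1)$ after a small deformation has phase slightly larger than $1$, hence $\operatorname{Im}Z<0$. Since $\operatorname{Im}Z$ is constant, it would have destabilized $E$ before the deformation.
\end{proof}

Now let $v\neq w$ be $\sigma$-admissible, and put $M=M_\sigma(v)$ and $N=M_\sigma(w)$. For $[E]\in M$ and $[F]\in N$, stability and Serre duality give $\Ext^i(F,E)=0$ for $i\neq1$. The spaces $\Ext^1(F,E)$ therefore form a twisted vector bundle
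\[ \cV \text{ on } M\times N, \qquad\text{with slices } V_F=\cV|_{M\times\{[F]\}}. \]
Its rank $\pr{v,w}$ is positive, since $v$ and $w$ are non-proportional vectors in the same closed positive cone of $\ell^\perp$. If $\Phi\colon\De(X)\to\De(M,\alpha_M)$ is the integral functor with kernel $\cE$, then
\begin{equation}\label{eq:VF}
V_F=\Phi(F^\vee)[1].
\end{equation}

The maps $\theta_v$ and $\theta_w$ embed $v^\perp\cap w^\perp$ isometrically into $H^2(M,\ZZ)$ and $H^2(N,\ZZ)$. For a real class $\omega$ orthogonal to $v$ and $w$, we also write $\omega$ for the class $\theta_v(\omega)+\theta_w(\omega)$ on $M\times N$. By the Fujiki relation, degrees with respect to $\omega$ are linear in $\omega$ up to a common positive factor. Hence \emph{stability is a convex condition on $\omega$}, both on $M$ and on $M\times N$.

\begin{exam}\label{ex:RZ}
Let $u$ be a primitive class of positive rank with $u^2\geqslant 0$. Suppose, as in \cite{RZ2}, that all $\mu_\omega$-semistable sheaves of class $u$ are stable and locally free. Choose $\beta$ such that $\beta\omega$ is their slope. Then $v=-u$ and $w=p$ are admissible for $\sigma_{\beta,\omega}$. Indeed, if a strictly semistable object of class $v$ had stable factors $E_i[1]$ and $k$ points, then a subsheaf of colength $k$ in $\bigoplus E_i$ would contradict the assumption. Since $\Ext^1(\OO_y,E[1])\cong E|_y$, the bundles $V_{\OO_y}$ are the wrong-way fibers.
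\end{exam}

\subsection{Complete families}

We consider a twisted bundle of rank $r$ up to tensoring with line bundles, that is, as a $\PP^{r-1}$-bundle. Choosing its transition matrices in $\mathrm{SL}_r$ defines its \emph{twist} in $H^2(-,\mu_r)$. On a simply connected manifold, two bundles $U,U'$ of the same rank and twist define an ordinary bundle $\sHom(U,U')$, and the determinant of a section of it is a holomorphic function. Slope stability is tested on twisted subsheaves.

\begin{defi}
Let $M$ and $N$ be irreducible holomorphic symplectic manifolds. A twisted bundle $\cU$ on $M\times N$ is \emph{complete} if its slices $U_n=\cU|_{M\times\{n\}}$ are simple and pairwise non-isomorphic, and satisfy $h^1(\sEnd\, U_n)\leqslant\dim N$.
\end{defi}

The first part of the next lemma is a version of \cite[Lemma 1.6]{RZ1}.

\begin{lem}\label{lem:complete}
If $\cU$ is complete, then the classifying map from $N$ to the moduli space of simple twisted bundles on $M$ is an open embedding. If moreover $M$ and $N$ are projective and all $U_n$ are $\mu_H$-stable, it identifies $N$ with a connected component of the moduli space of $\mu_H$-stable twisted sheaves. Every complete $\cU$ is rigid, that is, $H^1(M\times N,\sEnd\,\cU)=0$.
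\end{lem}

\begin{proof}
Near $[U_n]$ the moduli space embeds into $\CC^{\dim N}$, and an injective holomorphic map between manifolds of the same dimension is an open embedding. The image is compact, hence closed in the separated moduli space of stable sheaves. It also follows that the Kodaira--Spencer map $T_N\to R^1\pi_{N*}\sEnd\,\cU$ is an isomorphism. Since $\pi_{N*}\sEnd\,\cU=\OO_N$ and $H^1(\OO_N)=H^0(T_N)=0$, the Leray spectral sequence gives the last claim.
\end{proof}

\subsection{Hyperholomorphic bundles}

A twisted bundle on a compact hyperk\"ahler manifold is \emph{hyperholomorphic} if its holomorphic structure comes from a projective unitary connection whose curvature has type $(1,1)$ for every complex structure of the twistor family. We use the following results of Verbitsky \cite[Theorems 2.3, 2.5, 11.1 and Corollary 8.1]{Ver}; see \cite{AB} and \cite[\S6]{Mar20} for the twisted case.
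\begin{enumerate}
\item[(V1)] A hyperholomorphic bundle $U$ is polystable in every complex structure of the twistor family, and $c_2(\sEnd\, U)$ is invariant under the natural action of $\mathrm{SU}(2)$. Conversely, if $U$ is stable and $c_2(\sEnd\, U)$ is invariant, then its unique Hermite--Einstein connection is hyperholomorphic.
\item[(V2)] The dimensions of the cohomology groups of an untwisted hyperholomorphic bundle with $c_1=0$ are constant in the twistor family.
\end{enumerate}
On an irreducible holomorphic symplectic manifold $M$, the Lie algebra $\so(H^2(M,\RR))$ acts on $H^*(M,\RR)$, in a way which depends only on the cohomology ring \cite{LL}. If $W$ is spanned by the three K\"ahler classes of a hyperk\"ahler metric, then $\so(W)$ acts as the Lie algebra of the above $\mathrm{SU}(2)$. In the situation of \S\ref{sec:stab} we let $\so((v^\perp\cap w^\perp)_\RR)$ act diagonally on $H^*(M\times N,\RR)$.

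Next let $Y$ be a K3 surface with a hyperk\"ahler metric, whose K\"ahler classes $\omega_I$ span $W$. Consider the moduli space $M$ of irreducible anti-self-dual connections on a Hermitian bundle with $c_1\perp W$ and Mukai vector $-v$. Assume that $M$ is compact, connected and of positive dimension.
\begin{enumerate}
\item[(I1)] For each complex structure $I$, the space $M$ is the moduli space of $\mu_{\omega_I}$-stable vector bundles on $(Y,I)$. The $L^2$-metric is hyperk\"ahler for these complex structures, and after a rescaling its K\"ahler classes are the $\theta_v(\omega_I)$; see \cite{Ito} and \cite[Chapters 5, 6]{DK}.
\item[(I2)] The universal twisted bundle on $Y\times M$ is hyperholomorphic; see \cite[Theorem 4]{BJ} and \cite{Wra}.
\item[(I3)] Let $M'$ be hyperk\"ahler and let $\mathcal G$ be hyperholomorphic on $Y\times M'$, twisted only by a class from $M'$. If its restrictions to the fibers $Y$ have $c_1\perp W$ and $H^0=H^2=0$, then $R^1\pi_{M'*}\mathcal G$ is hyperholomorphic; see \cite{BBH} and \cite[Theorem 2]{BJ}.
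\end{enumerate}
Both (I2) and (I3) are curvature computations which are local on the second factor, so the twist plays no role in them.

Finally, let $\Gamma$ be a rational quadratic space of signature $(3,k)$. A vector or a subspace of $\Gamma_\RR$ is \emph{generic} if it is orthogonal to no non-zero element of $\Gamma$. We orient all positive $3$-spaces continuously. The following connectivity statement is standard.

\begin{lem}\label{lem:chain}
Any two generic positive $3$-spaces are joined by a finite chain of positive $3$-spaces in which consecutive members contain a common generic plane.
\end{lem}

\begin{proof}
Generic vectors are dense in every generic subspace, and the set of positive $3$-spaces is connected. So there is a path of frames of positive $3$-spaces which joins bases of the two given spaces consisting of generic vectors. Subdivide it finely, perturb the intermediate frames so that they consist of generic vectors, and exchange one vector at a time.
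\end{proof}

\section{K3 surfaces with large Picard number}

In this section we assume $\rho(X)\geqslant13$.

\subsection{Construction of an instanton model}

\begin{lem}\label{lem:model}
Let $\sigma$ have rational imaginary vector $\ell$, and let $L\subset\ell^\perp\cap\La$ be a sublattice of rank at most $2$. Then $L$ is contained in a primitive sublattice
\[ L'=\UU\oplus K\subset\ell^\perp\cap\La, \]
where $\UU$ is a hyperbolic plane and $K$ is negative definite, without roots, and of rank at most $\rk L$, such that the following holds.

Let $\sigma'$ be a small deformation of $\sigma$ whose imaginary vector $\ell'$ satisfies $\ell'^\perp\cap\La=L'$. Then there is an equivalence $\De(X)\cong\De(Y)$, with $Y$ a projective K3 surface, which maps $\UU$ to $H^0\oplus H^4$, maps $\ell'$ to an ample class $\omega$, and maps $\cP_{\sigma'}(1)$ onto $\cP_{\sigma_{\beta,t\omega}}(1)$ for some $\beta\perp\omega$ and $t\gg0$.
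\end{lem}

\begin{proof}
The lattice $A=\ell^\perp\cap\La$ has signature $(1,\rho)$ and rank at least $14$. Its discriminant group has at most $10$ generators, because $\Lambda$ is unimodular of rank $24$. So $A$ contains a hyperbolic plane $\UU$ by \cite[Corollary 1.13.5]{Nik}. The definite lattice $\UU^\perp\cap A$ has finitely many roots $\delta$. The condition that $L_\CC\cap g(\UU_\CC+\CC\delta)=0$ for all of them defines a non-empty Zariski open subset of $\mathrm{SO}(A_\CC)$. By the Borel density theorem it contains some $g\in\mathrm{SO}(A)$. Replace $\UU$ by $g\UU$, and let $L'$ be the saturation of $L+\UU$. Then $K=\UU^\perp\cap L'$ has no roots.

The projection of $x$ to $L'_\RR$ has positive square and is orthogonal to no root of $L'$. After moving the decomposition $\UU\oplus K$ by the Weyl group of $L'$, we may assume that a primitive isotropic vector $p_0\in\UU$ lies in the closure of the Weyl chamber of this projection. The roots of $\ell'^\perp\cap\La$ are those of $L'$. So $p_0$ also lies in the closure of the chamber of the real vector $x'$ of $\sigma'$.

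By the surjectivity of the period map, $\UU^\perp\subset\Lambda$ is Hodge isometric to $H^2(Y,\ZZ)$ for a projective K3 surface $Y$. As $K$ has no roots, the isometry can be chosen to map $\ell'$ to an ample class $\omega$. Extend it to $\varphi\colon\Lambda(X)\to\Lambda(Y)$ with $\varphi(p_0)=p$. Then $\varphi(x')$ is a positive multiple of some $-(1,\beta,s)$ with $\beta\omega=0$. For $t\gg0$ the real vector of $\sigma_{\beta,t\omega}$ is a positive combination of $\varphi(x')$ and $p$. Hence Lemma \ref{lem:compare} applies.
\end{proof}

The classes $\ell'$ allowed here are dense in a neighborhood of $\ell$ in $L'^\perp\subset\La\otimes\RR$. Let $v\in L$ be $\sigma$-admissible. By Example \ref{ex:geom}, the equivalence identifies $M_\sigma(v)$ either with $Y$, or with the space of all $\mu_\omega$-stable bundles of class $-\varphi(v)$. In the second case it is a compact instanton moduli space as in (I1).

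\subsection{Computation of Ext groups}

For Hilbert schemes the following formula is due to Addington \cite[Theorem 3.1]{Add} and Markman--Mehrotra \cite[Theorem 1.1]{MM}. We reduce to that case.

\begin{prop}\label{prop:ext}
Let $M=M_\sigma(v)$ be a moduli space on $X$ of dimension $2m$. For all $F,F'\in\De(X)$ there is an isomorphism of graded vector spaces
\begin{equation}\label{eq:ext}
\Ext^*_M(\Phi F,\Phi F')\cong\Ext^*_X(F,F')\otimes H^*(\PP^{m-1},\CC).
\end{equation}
\end{prop}

\begin{proof}
For $m=1$ the functor $\Phi$ is an equivalence \cite[\S7]{BM}. So let $v^2>0$.

\emph{Step 1: choice of a new period.} The projection of $\La$ to $v^\perp_\QQ$ is a lattice of signature $(1,\rho)$. The hyperplanes orthogonal to its vectors of bounded negative square are locally finite in the positive cone. After perturbing $\sigma$, we may thus assume that $\ell$ is rational, and that every class in $\ell^\perp\cap\La$ outside $\ZZ v$ has a projection of square at most $-(v^2+6)$. Apply Lemma \ref{lem:model} to $L=\ZZ v$, and replace $X$ by $Y$. Then $M$ is an instanton moduli space, and $W=\Pi_Y\oplus\RR\omega$ is generic for $\Gamma=L'^\perp_\QQ\subset H^2(Y,\QQ)$.

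The group $L'/\ZZ v$ has rank at most $2$, and the projection gives it a negative definite form. Lift a reduced basis to classes $a_i\in L'$ with $|\pr{a_i,v}|\leqslant v^2/2$. Then
\[ \Big(\sum k_ia_i\Big)^2\leqslant-\frac{v^2+6}{2}\sum k_i^2+\frac{v^2}{4}\Big(\sum|k_i|\Big)^2\leqslant-3\sum k_i^2 . \]
So the lattice $K_1$ spanned by the $a_i$ is negative definite without roots, and $L'=\ZZ v+K_1$.

Since $\rk K\leqslant1$, the lattice $L'^\perp$ contains a hyperbolic plane, with standard basis $e,f$. By unimodularity there is a class $u$ orthogonal to $e$, $f$ and $K_1$ with $\pr{u,v}=1$. The class $p_1=u+e-\frac12u^2f$ is isotropic. Pairing with $f$ shows that $L''=L'+\ZZ p_1$ is primitive. It is the orthogonal sum of the hyperbolic plane $\ZZ v+\ZZ p_1$ and the lattice $\{a-\pr{a,v}p_1\mid a\in K_1\}\cong K_1$. In particular $L''$ has only one positive direction, so the projection $z$ of $p_1$ to $L'^\perp_\QQ$ has $z^2<0$.

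Choose $h\in L''^\perp$ with $h^2>0$, and a very general positive plane $\Pi'$ orthogonal to $L''$ and $h$. Orient it so that $(\Pi',h)$ is positively oriented. The algebraic classes for the period $\Pi'$ span $L''_\QQ+\QQ h$. For a small irrational $\varepsilon>0$ put $\omega'=h-\varepsilon z$. Then $\pr{\omega',p_1}>0$, and $W'=\Pi'\oplus\RR\omega'$ is generic for $\Gamma$.

\emph{Step 2: twistor deformation.} Join $W$ to $W'$ as in Lemma \ref{lem:chain}. A K3 surface whose period is a generic plane in $\Gamma_\RR$ has N\'eron--Severi group $K$. As $K$ has no roots, its K\"ahler cone is the positive cone, so we can pass from one twistor family to the next. On such a surface all sheaves have degree $0$ for all K\"ahler classes in $\Gamma_\RR$. Hence the moduli space of stable bundles and its universal bundle $\cE$ do not change when we switch the K\"ahler class. Along each twistor family, the moduli space stays compact and connected by (I1). The dimensions of the groups $\Ext^i(\cE_y,\cE_{y'})$ between wrong-way fibers stay constant by (I2) and (V2). We arrive at a projective K3 surface $Y'$ with period $\Pi'$ and ample class $\omega'$, and at a compact moduli space $M'$ of $\mu_{\omega'}$-stable bundles.

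\emph{Step 3: $M'$ is a Hilbert scheme.} Since $K_1$ has no roots, there are a K3 surface $S$ and a Hodge isometry $\Lambda(Y')\cong\Lambda(S)$ under which $v=(-1,0,m-1)$, $p_1=(0,0,1)$, and $h$ is ample. They do not depend on $\varepsilon$. For $[\zeta]\in S^{[m]}$ and a fixed $t\gg 0$, the object $I_\zeta[1]$ has phase $1$ for $\sigma_{0,th}$. Its stable factors are $\OO_S[1]$ and $m$ points. It has no non-zero map to a point, so its proper subobjects of phase $1$ are zero-dimensional sheaves. Hence all $I_\zeta[1]$ are stable for every small deformation of $\sigma_{0,th}$ with $\operatorname{Im}Z(v)=0$ and $\operatorname{Im}Z(p_1)>0$.

Take a real algebraic class $\ell''$ close to $\omega'$ with $\ell''^\perp\cap\La=\ZZ v$. If $\varepsilon$ is small, $t\ell''$ is the imaginary vector of such a deformation on $S$. It is also the imaginary vector of a small deformation of $\sigma_{0,t\omega'}$ on $Y'$, for which the objects $E[1]$ with $[E]\in M'$ remain stable. The class $v$ is admissible for both deformations. Their moduli spaces are irreducible of dimension $2m$, so they equal $S^{[m]}$ and $M'$. Both real vectors pair positively with $v$, and $\ell''^\perp\cap\La$ has no roots. By Lemma \ref{lem:compare}, an equivalence $\De(Y')\cong\De(S)$ identifies the two families. Thus \eqref{eq:ext} holds for $M'$. By Step 2 it holds for $M$ when $F$ and $F'$ are skyscraper sheaves of points.

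\emph{Step 4: arbitrary objects.} Let $\eta$ generate $H^2(\OO_M)$ and consider the map
\begin{equation}\label{eq:alpha}
\bigoplus_{j=0}^{m-1}\Ext^{*-2j}(F,F')\longrightarrow\Ext^*(\Phi F,\Phi F'),\qquad(\xi_j)\longmapsto\sum_j\Phi(\xi_j)\eta^j .
\end{equation}
As in \cite[\S1.1]{MM}, it comes from a morphism of kernels $\bigoplus_j\OO_\Delta[-2j]\to\mathcal A$ on $Y\times Y$, where $\mathcal A$ is the kernel of $\Phi$ followed by its right adjoint. The cone of this morphism vanishes if \eqref{eq:alpha} is bijective for all $F=\OO_y$ and $F'=\OO_{y'}$. We know that the dimensions agree, so it suffices to prove injectivity for $y=y'$.

The functor $\Phi$ maps $\Ext^1(\OO_y,\OO_y)=T_yY$ to the Kodaira--Spencer classes of the family $\cE_y$, which are components of the Atiyah class of $\cE$. Let $\kappa$ generate $\Ext^2(\OO_y,\OO_y)=\bigwedge^2T_yY$. Up to a non-zero factor, $\tr\Phi(\kappa)$ is then the value at $y$ of the component of $c_2(\sEnd\,\cE)$ in $H^0(\Omega^2_Y)\otimes H^2(\OO_M)$. This is non-zero, since $\theta_v$ is injective on $H^{0,2}(Y)$. Now pull back the Serre pairing along \eqref{eq:alpha}. The summands with indices $i$ and $j$ are orthogonal if $i+j<m-1$, for degree reasons. They pair perfectly if $i+j=m-1$, because $\tr\Phi(\kappa)\,\eta^{m-1}\neq0$. So the pulled back pairing is non-degenerate, and \eqref{eq:alpha} is injective.
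\end{proof}

\subsection{Stability of the Ext bundle}

\begin{prop}\label{prop:large}
Let $v\neq w$ be $\sigma$-admissible, with $\ell$ rational. Then $\cV$ is complete and $\mu_\ell$-stable, and $c_2(\sEnd\,\cV)$ is annihilated by $\so(\Pi_X\oplus\RR\ell)$.
\end{prop}

\begin{proof}
There are no negative $\Ext$ groups between objects of $N$. So \eqref{eq:VF} and Proposition \ref{prop:ext} give $\Ext^i(V_F,V_{F'})\cong\Ext^i(F',F)$ for $i=0,1$. Thus $\cV$ is complete, and in particular simple.

Apply Lemma \ref{lem:model} to $L=\ZZ v+\ZZ w$, and let $\ell'$ be as in that lemma. If $v$ or $w$ becomes the class of a point of $Y$, then $\cV$ is a universal bundle or its dual. Otherwise $\cV=R^1\pi_{M\times N*}\sHom(\mathcal F,\cE)$ for the universal bundles of two instanton moduli spaces. In both cases (I1)--(I3) show that $\cV$ is hyperholomorphic for the metric with K\"ahler class $\ell'$. By (V1) the simple bundle $\cV$ is $\mu_{\ell'}$-stable, and $\so(\Pi_X\oplus\RR\ell')$ annihilates $c_2(\sEnd\,\cV)$. The class $\ell$ is both a convex combination and a limit of such classes $\ell'$, and the claims follow.
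\end{proof}

\section{K3 surfaces with arbitrary Picard number}

\subsection{Deformation of the moduli spaces}

Let $B$ be a small ball around $0$ in the space of deformations $X_b$ of $X=X_0$ on which $\NS(X)$ stays algebraic. It is an open subset of the period domain of $T(X)$ and has dimension $20-\rho(X)$. We shrink $B$ whenever necessary. The stability conditions $\sigma_{\beta,\omega}$ are defined, more generally than in Example \ref{ex:geom}, whenever $\omega$ is ample and $Z(\delta)\notin\RR_{\leqslant0}$ for all roots $\delta\in\La$ of positive rank \cite[Proposition 11.2]{Bri}.

\begin{lem}\label{lem:family}
Suppose that $\sigma$ equals $\sigma_{\beta,\omega}$ up to the action of $\widetilde{\mathrm{GL}}{}^+_2(\RR)$, where $\beta$ and the ray of $\omega$ are rational. Let $v$ be $\sigma$-admissible. Then there are stability conditions $\sigma_b$ on $X_b$ with the same central charge as $\sigma_0=\sigma$, for which $v$ is admissible. The spaces $M_{\sigma_b}(v)$ form a smooth proper family over $B$ with a twisted universal object.
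\end{lem}

\begin{proof}
This is an application of \cite{BLM}. Realize $B$ as an analytic open subset in the base of an algebraic family of lattice polarized K3 surfaces. For $t_0\gg0$, the $\sigma_{\beta,t_0\omega}$ form a stability condition over the base \cite[Theorem 1.3]{BLM}. The central charges $Z_t$ of $\sigma_{\beta,t\omega}$, for $1\leqslant t\leqslant t_0$, vanish on no root of $\La(X)$. Only finitely many vectors of square at least $-2$ in the dual lattice $\La(X)^\vee$ are annihilated by some $Z_t$. Remove from the base the closed locus of surfaces having an algebraic root which projects to one of these vectors. This locus does not contain $0$.

Mukai vectors of stable objects project to vectors of square at least $-2$ in $\La(X)^\vee$, and to non-zero vectors of non-negative square unless they are roots. So on the remaining base the support property holds with a constant independent of the fiber and of $t$. By the deformation theorem \cite[Theorem 22.2]{BLM} we can move from $t_0$ to $t=1$. The relative moduli space is proper \cite[Theorem 1.4]{BLM}, and stability is open, so there are no strictly semistable objects of class $v$ near $0$. The family is smooth because $v$ remains a Hodge class \cite[Theorem 1.4]{Per}.
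\end{proof}

\subsection{Stability of wrong-way fibers}

\begin{thm}\label{thm:duality}
Let $X$ be any projective K3 surface, and let $v\neq w$ be $\sigma$-admissible. Then $\cV$ is complete, and $V_F$ is slope stable with respect to $\theta_v(\ell)$ for every $[F]\in N$.
\end{thm}

Together with Lemma \ref{lem:complete} this gives Theorem \ref{thm:main}(1); to form the moduli space we perturb $\ell$ to a rational class. By Serre duality, interchanging $v$ and $w$ replaces $\cV$ by its dual. So the same bundle is a complete family of stable bundles in both directions.

\begin{proof}
The triple $(M,N,\cV)$ does not change under small deformations of $\sigma$ keeping $\ell$ orthogonal to $v$ and $w$. By convexity it suffices to treat a dense set of these, so let $x$ and $\ell$ be rational. It is enough to prove the conclusion of Proposition \ref{prop:large}. Indeed, $\cV$ is then hyperholomorphic by (V1), hence so are its slices, and simple polystable bundles are stable. In particular we may assume $\rho(X)\leqslant12$.

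The orbit of $p$ under autoequivalences spans $\La\otimes\QQ$, so we may assume $p\notin\QQ v+\QQ w$. A wall for $p$ is given by an equation $\pr{x,p}\pr{\ell,a}=\pr{x,a}\pr{\ell,p}$ with $a\notin\QQ p$. Hence we may also assume that $\sigma$ lies on no such wall. By \cite[\S\S10--13]{Bri}, a further autoequivalence brings $\sigma$ into the form required in Lemma \ref{lem:family}. We obtain families $M_b$, $N_b$ and $\cV_b$ over $B$. Put
\[ \Gamma=T(X)_\QQ\oplus\QQ\ell,\qquad W_b=\Pi_{X_b}\oplus\RR\ell . \]
Call $b$ \emph{general} if $\NS(X_b)=\NS(X)$, and \emph{special} if $\rho(X_b)\geqslant13$. For general $b$, and in particular for $b=0$, the space $W_b$ is generic for $\Gamma$. For special $b$, Proposition \ref{prop:large} applies to $\cV_b$.

\emph{Step 1: special points are dense in $B$ and in every hypersurface of $B$.} On a connected locally closed submanifold $B'\subset B$ of positive dimension, the Picard number jumps along a dense union of hypersurfaces \cite[Theorem 1.1]{Ogu}. By induction on the dimension, the points with $\rho\geqslant\rho(X)+\dim B'$ are dense in $B'$. If $B'$ has codimension at most $1$, this bound is at least $19$.

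The subalgebras $\so(W_b)=\bigwedge^2W_b$, for $b$ in a dense subset of $B$, span $\so(\Gamma_\RR)=\bigwedge^2\Gamma_\RR$. Hence $\so(\Gamma_\RR)$ annihilates $c_2(\sEnd\,\cV)$. Let $\cS(b)$ be the set of isomorphism classes of twisted bundles $\cU$ on $M_b\times N_b$, of the same rank as $\cV$, such that
\begin{itemize}
\item $\cU$ is complete and $\mu_\ell$-stable;
\item $\so(\Gamma_\RR)$ annihilates $c_2(\sEnd\,\cU)$;
\item the number $c_2(\sEnd\,\cU)\cdot\ell^{\dim M+\dim N-2}$ is the same as for $\cV$.
\end{itemize}
We know that $\cV_b\in\cS(b)$ for special $b$, and we have to show that $\cV_0\in\cS(0)$. Members of $\cS(b)$ are rigid by Lemma \ref{lem:complete}. They are hyperholomorphic by (V1), so their slices are stable.

\emph{Step 2: in a holomorphic family $\cU_b$, the condition $\cU_b\in\cS(b)$ is open.} The conditions on $c_2$ are topological. Stability is open, and so are simplicity of the slices and the bound on $h^1$. It remains to see that the slices stay pairwise non-isomorphic near a point $b_0$ with $\cU_{b_0}\in\cS(b_0)$. By Lemma \ref{lem:complete}, the classifying map from the total space of the $N_b$ to the relative moduli space of simple bundles is an immersion along $N_{b_0}$, hence locally injective there. This settles pairs $(n,n')$ near the diagonal. For $n\neq n'$ in $N_{b_0}$ we have $\Hom(U_n,U_{n'})=0$ by stability. The other pairs are therefore settled by semicontinuity and compactness.

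\emph{Step 3: $\cS(0)$ is finite, and $|\cS(b)|=|\cS(0)|$ for general $b$.} For $\cU\in\cS(0)$, the vector bundle $\sEnd\,\cU$ is polystable, of fixed rank, with $c_1=0$ and with $c_2$ of fixed degree. Such bundles form a bounded family \cite[Theorem 4.4]{Lan}. The algebra structures on them are parametrized by a scheme of finite type. Only finitely many isomorphism classes in such a family are rigid, so $\cS(0)$ is finite.

Join $W_b$ to $W_0$ as in Lemma \ref{lem:chain}, and deform both factors of $M_b\times N_b$ simultaneously along the corresponding twistor lines. To see that this is possible, suppose that we have reached a pair $(M',N')$ whose period is a generic plane in $\Gamma_\RR$. The Picard groups of $M'$ and $N'$ are orthogonal to $\Gamma$, while both manifolds have a K\"ahler class in $\Gamma_\RR$. So they contain no curves, and their K\"ahler cones are the positive cones \cite{Huy03}. We can therefore switch to the next twistor line. All sheaves on $M'\times N'$ have degree $0$ for every K\"ahler class in $\Gamma_\RR$, so this switch does not affect stability.

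Along each twistor line, (V1) gives a bijection between the stable bundles on any two fibers for which $c_2(\sEnd)$ is annihilated by $\so(\Gamma_\RR)$. For such bundles, completeness means that $h^1(\sEnd\,U_n)\leqslant\dim N$, and that $h^0(\sHom(U_n,U_{n'}))$ is $1$ for $n=n'$ and $0$ otherwise. So it is preserved, by (V2).

At the end of the chain we have two marked manifolds with period $\Pi_X$ and K\"ahler classes $\theta_v(\ell)$ and $\theta_w(\ell)$. By the global Torelli theorem \cite[Theorem 1.3]{Mar11} they are isomorphic to $M$ and $N$, compatibly with the markings. The conditions on $c_2$ involve only the cohomology ring and the markings. We obtain a bijection $\cS(b)\to\cS(0)$.

\emph{Step 4: every $\cU\in\cS(0)$ extends to a family over $B$.} As $\cU$ is rigid, the Kuranishi space of the pair $(M\times N,\PP(\cU))$ is a closed subgerm of $\Def(M)\times\Def(N)$. Let $D$ be the germ at $\Pi_X$ of the period domain of $\Gamma$, embedded diagonally in this product by the local Torelli theorem. It contains $B$.

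Let $\omega\in\Gamma_\RR\cap\Pi_X^\perp$ be close to $\ell$. It is the sum of a positive multiple of $\ell$ and a transcendental class, so $\cU$ is $\mu_\omega$-stable. By (V1) the bundle $\cU$ deforms along the twistor line of $\omega$. In the standard chart of $D$, with values in $(\Gamma_\RR\cap\Pi_X^\perp)\otimes\CC$, this twistor line is $\CC\omega$. If a holomorphic germ vanishes on all these lines, then its homogeneous components vanish on an open set of real vectors, so the germ is zero. Hence the Kuranishi space of the pair contains $D$.

\emph{Step 5: comparison with $\cV$.} Extend the finitely many members of $\cS(0)$ over $B$. By Step 2 the extensions lie in $\cS(b)$ for all $b$. They remain pairwise non-isomorphic, since two of them either have different twists or satisfy $\Hom=0$ at $b=0$. By Step 3 they exhaust $\cS(b)$ for general $b$. On the other hand, $\cV_b\in\cS(b)$ on a non-empty open subset of $B$, by Steps 1 and 2. So for one of the extensions, say $\cU$, we have $\cV_b\cong\cU_b$ for a non-meager set of points $b$.

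In particular $\cV$ and $\cU$ have the same twist on the total space of the family $M_b\times N_b$. Let $\pi$ be its projection to $B$. The sheaf $\pi_*\sHom(\cV,\cU)$ is reflexive of rank one, hence free; let $s$ be a generator. Then $\det s$ is a holomorphic function on $B$. Suppose that it vanishes at $0$. Then it vanishes on an irreducible hypersurface $B'\subset B$. The section $s$ does not vanish identically over $B'$, since otherwise it would be divisible by an equation of $B'$. By Step 1 there is a special point $b\in B'$ with $s_b\neq0$. But $\cV_b$ and $\cU_b$ are stable of the same rank and determinant, so $s_b$ is an isomorphism. This contradicts $\det s_b=0$. Therefore $s_0$ is an isomorphism, and $\cV_0\in\cS(0)$.
\end{proof}

\subsection{A smooth connected component}

\begin{thm}\label{thm:any}
Let $M=M_\sigma(v)$ and $N=M_\tau(w)$ be any two moduli spaces on $X$. There are a small deformation $\sigma'$ of $\sigma$ and an autoequivalence which identifies $N$ with $M_{\sigma'}(w')$, where $v\neq w'$ are both $\sigma'$-admissible. Consequently $N$ is a smooth connected component, consisting of vector bundles, of a moduli space of slope stable $\alpha_M$-twisted sheaves on $M$.
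\end{thm}

\begin{proof}
Let $G\subset\mathrm O(\La)$ be the image of the group of orientation preserving Hodge isometries of $\Lambda$. It has finite index and contains the reflections in roots. Let $C_v\subset v^\perp$ and $C_w\subset w^\perp$ be small open cones of real algebraic classes, spanned by imaginary vectors of small deformations of $\sigma$ and $\tau$.

We first shrink these cones so that $C_v\cap gC_w\neq\emptyset$ implies $gw\neq v$ for $g\in G$. There is nothing to do unless $w\in Gv$, and then we may assume $w=v$. If $v^2>0$ or $\rho=1$, the stabilizer $G_v$ acts properly discontinuously on the space of positive rays in $v^\perp$. Otherwise it does so on the space of positive rays in $v^\perp/\RR v$. These spaces have positive dimension. So $C_v$ and $C_w$ contain non-empty open subcones with disjoint $G_v$-orbits, as required.

Next we find $g\in G$ with $C_v\cap gC_w\neq\emptyset$. Let $\mathbf G$ be the identity component of $\mathrm{SO}(\La\otimes\RR)$. Choose $\ell_0\in C_v$ and $\ell_1\in C_w$ of square $1$, and $h\in\mathbf G$ with $h\ell_1=\ell_0$. Choose real isotropic vectors $e_\pm\in\ell_0^\perp$ such that $\pr{e_+,e_-}$, $\pr{e_+,v}$ and $\pr{e_-,hw}$ are non-zero. Let $a_t\in\mathbf G$ multiply $e_\pm$ by $t^{\pm1}$ and fix their orthogonal complement. As $t\to\infty$, it tends to infinity in every simple factor of $\mathbf G$. Since $G\cap\mathbf G$ is a lattice, the action of $a_t$ on the quotient is mixing \cite{HM}. Hence there are elements
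\[ g=o_1a_tho_2\in G \]
with $t$ arbitrarily large and $o_1,o_2\in\mathbf G$ arbitrarily close to $1$. For $\xi,\eta\in\RR$ put
\[ \ell=o_1(\ell_0+\xi e_++t^{-1}\eta e_-),\quad\text{so that}\quad g^{-1}\ell=o_2^{-1}h^{-1}(\ell_0+t^{-1}\xi e_++\eta e_-). \]
The conditions $\pr{\ell,v}=\pr{g^{-1}\ell,w}=0$ form a linear system in $\xi$ and $\eta$. It is a small perturbation of the system $\xi\pr{e_+,v}=\eta\pr{e_-,hw}=0$, so it has a small solution. For this solution $\ell\in C_v\cap gC_w$.

Let $\sigma'$ and $\tau'$ be small deformations of $\sigma$ and $\tau$ whose imaginary vectors are positive multiples of $\ell$ and $g^{-1}\ell$. Let $x_1$ and $x_2$ be their real vectors. Since $g$ preserves the orientation, $x_1$ and $gx_2$ lie in the same positive cone of $\ell^\perp$. After multiplying $g$ by reflections in roots of $\ell^\perp\cap\La$, which fix $\ell$, they lie in the same chamber. By Lemma \ref{lem:compare}, an autoequivalence inducing $g$ maps $\cP_{\tau'}(1)$ onto $\cP_{\sigma'}(1)$. So $w'=gw\neq v$ has the required properties. The last claim follows from Theorem \ref{thm:duality} and Lemma \ref{lem:complete}.
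\end{proof}

\begin{rem}\label{rem:twist}
The twist cannot be dropped. Let $M$ be a non-fine moduli space of dimension $2$. Then $T(X)$ embeds into $T(M)$ with index larger than $1$ by \cite[Proposition 6.4]{Muk}. If $X$ were a component of a moduli space of untwisted stable sheaves on $M$, the same result would embed $T(M)$ into $T(X)$. Comparing discriminants gives a contradiction.
\end{rem}

\section{Arbitrary polarizations}

In this section $M$ is a fine moduli space on $X$, of dimension $d$ and with Beauville--Bogomolov form $q$. By a \emph{family over $N$} we mean a vector bundle on $M\times N$ twisted only by a Brauer class from $N$. Its slices are ordinary vector bundles, and they form a bounded set.

\subsection{Stability of syzygy bundles}

For real ample classes $A$ and $H$ put
\[ \Theta(A,H)=\frac{d\,A}{q(A)}-\frac{H}{q(A,H)},\qquad \tau(A,H)=\Big(\frac{A^d}{d\;A\cdot H^{d-1}}\Big)^{1/(d-1)} . \]
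By the Fujiki relation, every divisor class $c$ satisfies
\begin{equation}\label{eq:theta}
q(c,\Theta(A,H))=d\,\frac{c\cdot A^{d-1}}{A^d}-\frac{c\cdot H^{d-1}}{A\cdot H^{d-1}} .
\end{equation}

\begin{prop}\label{prop:syz}
Let $A$ and $H$ be very ample divisors such that $\Theta=\Theta(A,H)$ and $A-\tau H$ are ample, where $\tau=\tau(A,H)$. Let $(V_n)$ be a family over $N$ of $\mu_\Theta$-stable bundles. Then for $k\gg0$ all the bundles
\[ K_n=\ker\big(H^0(V_n(kA))\otimes\OO_M\longrightarrow V_n(kA)\big) \]
are $\mu_H$-stable.
\end{prop}

The hypotheses on $A$ and $H$ do not involve the bundles. This is what will allow us to iterate the construction.

\begin{proof}
Degrees and slopes refer to $H$. All estimates are for $k\to\infty$, and are uniform in $n$ and in the subsheaves considered. Put $a=H^d$ and $b_j=\binom{j+d-2}{d-2}$. Let $T$ be a torsion free sheaf and $C$ a general intersection of $d-1$ members of $|H|$. Filtering sections by their order of vanishing along $C$ gives
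\begin{equation}\label{eq:filter}
h^0(T)\leqslant\sum_{j\geqslant0}b_j\,h^0(T(-jH)|_C).
\end{equation}
If $T$ is semistable, consecutive Harder--Narasimhan slopes of $T|_C$ differ by at most $a$, by the Grauert--M\"ulich theorem \cite[Theorem 3.1.2]{HL}.

Write $V=V_n(kA)$ and $K=K_n$. We may assume that $V$ is globally generated and has no higher cohomology. By Riemann--Roch,
\[ \lambda:=-\frac1{\mu(K)}=\frac{h^0(V)-\rk V}{\deg V}=\frac{(\tau k)^{d-1}}{(d-1)!}+O(k^{d-2}). \]
Suppose that $K$ is not stable. Choose a saturated stable subsheaf $0\neq S\subsetneq K$ with $\mu(S)=\mu_{\max}(K)$. Following Butler \cite{But}, let $R\subset H^0(V)$ be the smallest subspace with $S\subset R\otimes\OO$, and put $Q=(R\otimes\OO)/S$. This sheaf is torsion free and globally generated. If $G\subset V$ is the subsheaf generated by $R$, there is an exact sequence
\[ 0\longrightarrow J\longrightarrow Q\longrightarrow G\longrightarrow0 . \]
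Since $J\subset K/S$ and $\mu(S)=\mu_{\max}(K)\leqslant0$, we have $\deg J\leqslant0$. The inequality $\mu(S)\geqslant\mu(K)$ reads
\begin{equation}\label{eq:destab}
\rk S\geqslant\lambda\deg Q .
\end{equation}
In particular $\deg Q\leqslant\deg V=O(k)$.

\emph{Step 1: the slopes of $Q$ are large.} Let $Q^-=Q/Q^+$ be the last Harder--Narasimhan factor of $Q$, and let $R^+$ be the kernel of $R\to H^0(Q^-)$. Let $S^-$ be the kernel of $(R/R^+)\otimes\OO\to Q^-$, and let $\bar S\subset S^-$ be the image of $S$. By the minimality of $R$ we have $\bar S\neq0$, so $\mu(\bar S)\geqslant\mu(S)\geqslant-1/\lambda$. By the snake lemma $S^-/\bar S$ is a quotient of $Q^+$, and so has non-negative degree. Thus $\deg\bar S\leqslant-\deg Q^-$, and
\[ \lambda\deg Q^-\leqslant\rk\bar S\leqslant h^0(Q^-)-\rk Q^- . \]
Let $\mu_1\geqslant\mu_2\geqslant\dots\geqslant0$ be the Harder--Narasimhan slopes of $Q^-|_C$, repeated according to the ranks. A semistable bundle of rank $r$ and slope $\mu$ on $C$ has $h^0\leqslant r\max(\mu+1,0)$. So \eqref{eq:filter} gives
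\[ h^0(Q^-)-\rk Q^-\leqslant\sum_i\psi(\mu_i),\qquad\psi(\mu)=-1+\sum_{j\geqslant0}b_j\max(\mu-ja+1,0). \]
The function $\psi$ is convex, $\psi(0)=0$, and $\psi(\mu)/\mu\sim(\mu/a)^{d-1}/d!$ as $\mu\to\infty$. As $\rk\bar S>0$, we get $\mu_1>0$, and then $\lambda\leqslant\psi(\mu_1)/\mu_1$ by convexity. Hence
\[ \mu_1\geqslant(1-o(1))\,d^{1/(d-1)}\tau ak . \]
Since $\sum\mu_i=O(k)$, only $O(1)$ of the $\mu_i$ exceed $\mu_1/2$. Consecutive ones differ by at most $a$, so all of them equal $\mu_1-O(1)$. Thus $\mu_{\min}(Q)\geqslant\mu_1-O(1)$, which forces $\rk Q=O(1)$. Applying Grauert--M\"ulich to each Harder--Narasimhan factor of $Q$, we obtain
\begin{equation}\label{eq:mumin}
\mu_{\min}(Q|_C)\geqslant(1-o(1))\,d^{1/(d-1)}\tau ak .
\end{equation}

\emph{Step 2: $J=0$.} Fix $\tau'$ with $\tau<\tau'<d^{1/(d-1)}\tau$ such that $A-\tau'H$ is ample. Put
\[ t=\lfloor\tau'k\rfloor,\qquad n_t=\sum_{j=0}^tb_j,\qquad e_t=\sum_{j=0}^tb_j\big(ja-\chi(\OO_C)\big). \]
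Then $n_t-\lambda\geqslant\varepsilon k^{d-1}$ and $e_t\geqslant\varepsilon k^d$ for a constant $\varepsilon>0$. By \eqref{eq:mumin} we have $H^1(Q(-jH)|_C)=0$ for $j\leqslant t$. So the sections in $R$ which lie in $I_C^{t+1}Q$ form a subspace of codimension at most $n_t\deg Q-e_t\rk Q$.

Fix a divisor $D_0$ such that all $V_n^\vee(D_0)$ are globally generated. Put $L_k=\OO(kA+D_0)$ and $g=\rk G$. Then $G$ embeds into $L_k^{\oplus g}$, so the above subspace embeds into $H^0(I_C^{t+1}L_k)^{\oplus g}$. The ideal $I_C^{t+1}$ has a resolution by sums of line bundles $\OO(-jH)$ with $t+1\leqslant j\leqslant t+d-1$; see \cite{BE}. Hence $H^1(I_C^{t+1}L_k)=0$ by Kodaira vanishing, and $h^0(I_C^{t+1}L_k)\leqslant h^0(L_k)-n_t\deg L_k+e_t$. Put
\[ \Delta=g\deg L_k-\deg Q\geqslant g\deg L_k-\deg G\geqslant0 . \]
Adding the two estimates gives
\[ \dim R\leqslant g\,h^0(L_k)-n_t\Delta-e_t\rk J . \]
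On the other hand, \eqref{eq:destab} gives $\dim R\geqslant g\lambda\deg L_k-\lambda\Delta$. Since $h^0(L_k)-\lambda\deg L_k=O(k^{d-1})$, we conclude that
\[ (n_t-\lambda)\Delta+e_t\rk J\leqslant O(k^{d-1}). \]
Therefore $J=0$ and $\Delta=O(1)$.

\emph{Step 3: conclusion.} Now $Q=G$. Put $c=c_1(G(-kA))$. The class $gD_0-c$ is zero or effective, of bounded degree $\Delta$. So $(g,c)$ lies in a finite set independent of $k$. Let $C'$ be a general intersection of $d-1$ members of $|A|$. The bundle $G(-kA)|_{C'}\subset\OO_{C'}(D_0)^{\oplus g}$ has bounded degree, hence bounded Harder--Narasimhan slopes. So $h^0(G(-jA)|_{C'})$ equals the Euler characteristic for $j\leqslant k-O(1)$, vanishes for $j\geqslant k+O(1)$, and is $O(1)$ in between. Using \eqref{eq:filter} with $A$ in place of $H$, we find
\[ h^0(G)\leqslant g\,\chi(\OO(kA))+\frac{c\cdot A^{d-1}}{(d-1)!}k^{d-1}+O(k^{d-2}). \]
Put $\lambda_0=\chi(\OO(kA))/(kA\cdot H^{d-1})$. By \eqref{eq:theta} and Riemann--Roch,
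\begin{align*}
\frac{\rk S}{\deg Q}\leqslant\frac{h^0(G)}{\deg G}&\leqslant\lambda_0\Big(1+\frac{q(c,\Theta)}{k\,g}+O(k^{-2})\Big),\\
\lambda&=\lambda_0\Big(1+\frac{q(c_1(V_n),\Theta)}{k\rk V_n}+O(k^{-2})\Big).
\end{align*}
The bundle $V_n$ is $\mu_\Theta$-stable and contains $G(-kA)$, and $(g,c)$ ranges over a finite set. So these estimates contradict \eqref{eq:destab} for $k\gg0$, unless $g=\rk V_n$ and $c=c_1(V_n)$. In that case $\lambda\deg Q=\rk K>\rk S$, which also contradicts \eqref{eq:destab}.
\end{proof}

\subsection{A smooth connected component}

\begin{lem}\label{lem:syzcomplete}
In Proposition \ref{prop:syz}, if $(V_n)$ is complete, then so is $(K_n)$ for $k\gg0$.
\end{lem}

\begin{proof}
The $K_n$ form a family over $N$ by cohomology and base change. If $d=2$, then $K_n[1]$ is the spherical twist of $V_n(kA)$ around $\OO_M$, so all $\Ext$ groups are preserved.

Let $d\geqslant4$. Since $H^1(\OO_M)=0$, we have $H^0(K_{n'})=H^1(K_{n'})=0$. For $k\gg0$ we also have $\Ext^i(V_n(kA),\OO_M)=0$ for $i\leqslant2$. The defining sequences now give
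\begin{align*}
\Hom(K_n,K_{n'})&\cong\Ext^1(V_n(kA),K_{n'})\cong\Hom(V_n,V_{n'}),\\
\Ext^1(K_n,K_n)&\hookrightarrow\Ext^2(V_n(kA),K_n)\cong\Ext^1(V_n,V_n).
\end{align*}
As the $V_n$ are stable and pairwise non-isomorphic, the claim follows.
\end{proof}

\begin{thm}\label{thm:everyH}
Let $M$ be a fine moduli space on $X$, let $H$ be any ample divisor on $M$, and let $N$ be any moduli space on $X$. Then there is a complete family over $N$ of $\mu_H$-stable vector bundles on $M$. It identifies $N$ with a smooth connected component of a moduli space of $\mu_H$-stable sheaves on $M$.
\end{thm}

\begin{proof}
Let $\Omega$ be the cone of real ample classes for which there is a complete family over $N$ of slope stable bundles. It is non-empty by Theorems \ref{thm:duality} and \ref{thm:any}.

It is also open. Indeed, place a given class of $\Omega$ in the interior of a simplex with rational ample vertices. A saturated subsheaf of a slice which destabilizes somewhere on the simplex does so at a vertex. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, such subsheaves have only finitely many ranks and first Chern classes. So on the simplex the stability of all slices is expressed by finitely many strict linear inequalities.

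Let $H_0$ be any real ample class, scaled so that $q(H_0)=d-1$. Then $\Theta(H_0,H_0)=H_0$ and $\tau(H_0,H_0)=d^{-1/(d-1)}<1$. The derivative of $A\mapsto\Theta(A,H_0)$ at $H_0$ is $d/(d-1)$ on $H_0^\perp$ and $-1$ on $\RR H_0$. By the implicit function theorem, $H_0$ has a neighborhood $O$ with the following property: for all $H_1,H_2\in O$ there is a real ample class $A$ such that
\[ \Theta(A,H_2)=H_1\quad\text{and}\quad A-\tau(A,H_2)H_2\text{ is ample}. \]

Suppose that $O$ meets $\Omega$, and let $H_2\in O$ be rational. Since $\Omega$ is open, there is a rational ample class $A$ such that $\Theta(A,H_2)\in\Omega$ and $A-\tau(A,H_2)H_2$ is ample. These conditions persist when $A$ and $H_2$ are replaced by very ample multiples. So $H_2\in\Omega$ by Proposition \ref{prop:syz} and Lemma \ref{lem:syzcomplete}.

Thus every ample class in the closure of $\Omega$ has a neighborhood all of whose rational points lie in $\Omega$. Since the ample cone is connected, $\Omega$ is dense in it and contains every rational ample class. The last claim follows from Lemma \ref{lem:complete}.
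\end{proof}

\begin{thebibliography}{BBMVZ}

\bibitem[Add]{Add} N. Addington, \emph{New derived symmetries of some hyperk\"ahler varieties}, Algebr. Geom. 3 (2016).

\bibitem[AB]{AB} B. Anchouche, I. Biswas, \emph{Einstein--Hermitian connections on polystable principal bundles over a compact K\"ahler manifold}, Amer. J. Math. 123 (2001).

\bibitem[BBH]{BBH} C. Bartocci, U. Bruzzo, D. Hern\'andez Ruip\'erez, \emph{A hyperk\"ahler Fourier transform}, Differential Geom. Appl. 8 (1998).

\bibitem[BJ]{BJ} C. Bartocci, M. Jardim, \emph{Hyperk\"ahler Nahm transform}, arXiv:math/0312045.

\bibitem[BLM+]{BLM} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).

\bibitem[BM]{BM} A. Bayer, E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).

\bibitem[BBMVZ]{BBMVZ} N. Bignami, L. Buelli, I. Mac\'ias Tarr\'io, R. Vacca, V. Zuliani, \emph{On moduli spaces of vector bundles on $K3^{[n]}$-type IHS manifolds}, arXiv:2606.23622.

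\bibitem[Bri]{Bri} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[BE]{BE} D. Buchsbaum, D. Eisenbud, \emph{Generic free resolutions and a family of generically perfect ideals}, Adv. Math. 18 (1975).

\bibitem[But]{But} D. Butler, \emph{Normal generation of vector bundles over a curve}, J. Differential Geom. 39 (1994).

\bibitem[DK]{DK} S. Donaldson, P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford Univ. Press, 1990.

\bibitem[ELM]{ELM} L. Ein, R. Lazarsfeld, Y. Mustopa, \emph{Stability of syzygy bundles on an algebraic surface}, Math. Res. Lett. 20 (2013).

\bibitem[Har]{Har} H. Hartmann, \emph{Cusps of the K\"ahler moduli space and stability conditions on K3 surfaces}, Math. Ann. 354 (2012).

\bibitem[HM]{HM} R. Howe, C. Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. 32 (1979).

\bibitem[Hu03]{Huy03} D. Huybrechts, \emph{The K\"ahler cone of a compact hyperk\"ahler manifold}, Math. Ann. 326 (2003).

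\bibitem[Hu08]{Huy08} D. Huybrechts, \emph{Derived and abelian equivalence of K3 surfaces}, J. Algebraic Geom. 17 (2008).

\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[Ito]{Ito} M. Itoh, \emph{Quaternion structure on the moduli space of Yang--Mills connections}, Math. Ann. 276 (1987).

\bibitem[KRZ]{KRZ} A. Krug, F. Reede, Z. Zhang, \emph{Moduli spaces of generalised tautological bundles on Hilbert schemes}, arXiv:2510.11298.

\bibitem[Lan]{Lan} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem[LL]{LL} E. Looijenga, V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).

\bibitem[Ma11]{Mar11} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in: Complex and differential geometry, Springer, 2011.

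\bibitem[Ma20]{Mar20} E. Markman, \emph{The Beauville--Bogomolov class as a characteristic class}, J. Algebraic Geom. 29 (2020).

\bibitem[MM]{MM} E. Markman, S. Mehrotra, \emph{Integral transforms and deformations of K3 surfaces}, arXiv:1507.03108.

\bibitem[MYY]{MYY} H. Minamide, S. Yanagida, K. Yoshioka, \emph{Some moduli spaces of Bridgeland's stability conditions}, Int. Math. Res. Not. (2014).

\bibitem[Muk]{Muk} S. Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties, Oxford Univ. Press, 1987.

\bibitem[Nik]{Nik} V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980).

\bibitem[OG]{OG} K. O'Grady, \emph{HK manifolds of Type $K3^{[a^2+1]}$ as moduli spaces of projective bundles on HK manifolds of Type $K3^{[2]}$}, arXiv:2606.03775.

\bibitem[Ogu]{Ogu} K. Oguiso, \emph{Local families of K3 surfaces and applications}, J. Algebraic Geom. 12 (2003).

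\bibitem[Per]{Per} A. Perry, \emph{The integral Hodge conjecture for two-dimensional Calabi--Yau categories}, Compos. Math. 158 (2022).

\bibitem[Ree]{Ree} F. Reede, \emph{Stability and certain $\PP^n$-functors}, arXiv:2206.04578.

\bibitem[RZ1]{RZ1} F. Reede, Z. Zhang, \emph{Examples of smooth components of moduli spaces of stable sheaves}, arXiv:1908.00368.

\bibitem[RZ2]{RZ2} F. Reede, Z. Zhang, \emph{Stability of some vector bundles on Hilbert schemes of points on K3 surfaces}, arXiv:2103.10328.

\bibitem[Rek]{Rek} N. Rekuski, \emph{Stability of kernel sheaves associated to rank one torsion-free sheaves}, arXiv:2303.13459.

\bibitem[Sch]{Sch} U. Schlickewei, \emph{Stability of tautological vector bundles on Hilbert squares of surfaces}, arXiv:0909.1888.

\bibitem[Sta]{Sta} D. Stapleton, \emph{Geometry and stability of tautological bundles on Hilbert schemes of points}, arXiv:1409.8229.

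\bibitem[Ver]{Ver} M. Verbitsky, \emph{Hyperholomorphic bundles over a hyperk\"ahler manifold}, J. Algebraic Geom. 5 (1996).

\bibitem[Wan]{Wan} M. Wandel, \emph{Tautological sheaves: stability, moduli spaces and restrictions to generalised Kummer varieties}, arXiv:1308.4304.

\bibitem[Wra]{Wra} A. Wray, \emph{Moduli spaces of Hermite--Einstein connections over K3 surfaces}, Ph.D. thesis, University of Oregon, 2020.

\end{thebibliography}

\end{document}
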